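\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\ent}{{\mathsf h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\seq}{\subseteq}
\newcommand{\stm}{\setminus}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Freiman's lemma without commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
We extend Freiman's dimension lemma, up to a lower-order term, to all groups,
with the number of generators in the role of the dimension. Namely, for a
finite non-empty subset $A$ of a group, (i) if $|A^2|\le K|A|$, then $\gen A$
is generated by a finite subgroup and at most $(2+o(1))K$ further elements,
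and (ii) if $\gen A$ is torsion-free and needs $d$ generators, then
$|A^2|\ge(1-o(1))\big(d|A|-\binom d2\big)$. Both main terms are sharp.
\end{abstract}

\maketitle

\section{Introduction. Statement of Results}

For subsets $A$ and $B$ of a multiplicatively written group, let
  $$ AB := \{ab\colon a\in A,\ b\in B\}\quad\text{and}\quad A^2:=AA. $$
We write $\gen A$ for the subgroup generated by $A$, and $d(G)$ for the
smallest number of generators of a group $G$.

One of the first facts in the structure theory of set addition is that a set
with small doubling has small dimension.

\begin{theorem}[Freiman {\cite[Lemma~1.14]{b:f}}]\label{t:f}
If $A$ is a finite non-empty subset of a torsion-free abelian group and
$d=d(\gen A)$, then
\begin{equation}\label{e:f}
  |A^2| \ge d|A|-\binom d2.
\end{equation}
\end{theorem}

The lemma is usually stated in terms of the affine dimension of $A$, which is
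$d-1$ or $d$. For all $k\ge d\ge2$, equality is attained by the $k$-element
set
\begin{equation}\label{e:ex}
  \{e_1+je_2\colon 0\le j\le k-d+1\}\cup\{e_3,\dotsc,e_d\}\seq\Z^d.
\end{equation}
Since $d\le|A|$, it follows from~\eqref{e:f} that $|A^2|\le K|A|$ implies
$d<2K$.

In abelian groups with torsion, bounds linear in $K$ are much harder to
obtain. The following one has the same constant $2$.

\begin{theorem}[Green--Tao~\cite{b:gt}]\label{t:gt}
If $A$ is a finite non-empty subset of a group of exponent $2$, and
$|A^2|\le K|A|$, then
  $$ d(\gen A) \le \log_2|A|+2K+O\big(\sqrt K\log 2K\big). $$
\end{theorem}

For other abelian groups, see Schoen~\cite{b:sch}, Cwalina and
Schoen~\cite{b:cws}, Even-Zohar and Lovett~\cite{b:el}, and Jing, Kong, and
Roy~\cite{b:jkr}.

Theorem~\ref{t:f} is proved by convexity and Theorem~\ref{t:gt} by
compressions, and it has not been known whether their conclusions survive
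without commutativity. In the ordered groups the question was studied by
Freiman, Herzog, Longobardi, Maj, Plagne, and Stanchescu.

\begin{theorem}[{\cite[Theorem~4]{b:fh}}]\label{t:fh}
If $A$ is a finite subset of an ordered group with $|A|\ge5$ and
$|A^2|=3|A|-3+b$, where $b\ge1$, then $d(\gen A)\le b+2$.
\end{theorem}

For $K>3$ this bound grows with $|A|$. Breuillard, Green, and
Tao~\cite{b:bgt2} proved a dimension lemma for the torsion-free nilpotent
groups, covering a $K$-approximate group by $\exp(K^{O(1)})$ cosets of a
subgroup of dimension at most $K^9$. In an arbitrary group, their structure
theorem~\cite{b:bgt1} shows that $\gen A$ is generated by a finite subgroup
and $O_K(1)$ elements, with no explicit dependence on $K$. Quasipolynomial
versions of that theorem have appeared very recently; see~\cite{b:q} and the
announcement of Jing and Tran~\cite{b:jt}. They cover $A$ by
$\exp((\log 2K)^{O(1)})$ cosets of a subgroup with few generators modulo a
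finite subgroup. Passing from this subgroup to $\gen A$ by a covering
argument of Chang's type~\cite{b:ch}, one misses the linear order by a power
of $\log K$.

We obtain the linear order, and indeed the sharp main terms, in all groups.
The implicit constants below are absolute and effective.

\begin{theorem}\label{t:all}
Let $A$ be a finite non-empty subset of a group. If $|A^2|\le K|A|$, then
$\gen A$ is generated by a finite subgroup together with at most
$2K+O(K^{0.99})$ elements. Moreover,
  $$ d(\gen A) \le \log_2|A|+2K+O(K^{0.99}). $$
\end{theorem}

\begin{theorem}\label{t:tf}
Let $A$ be a finite non-empty subset of a torsion-free group. If
$d=d(\gen A)$, then
  $$ |A^2| \ge d|A|-\binom d2-O\big(d^{0.99}|A|\big). $$
\end{theorem}

The set $\F_2^m\times\{e_1,\dotsc,e_n\}\seq\F_2^m\times\Z^n$, for which
$K=(n+1)/2$, shows that the main terms in Theorem~\ref{t:all} are best
possible. For Theorem~\ref{t:tf} this is shown by~\eqref{e:ex}; note that the
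relative error there is $O(d^{-0.01})$, whatever the size of $A$. We have not
optimized the exponent $0.99$, and we do not know whether~\eqref{e:f} holds
with no error term in every torsion-free group. Already for $d=3$ this would
be a weak form of Freiman's $(3k-4)$-conjecture for such groups
(see~\cite{b:bps}), on which our results have no bearing.

Both theorems are proved in Section~\ref{s:proofs}. We start with a subgroup
of which $A$ meets not too many cosets, and enlarge it for as long as a few
new generators merge many of these cosets. When this is no longer possible,
the Katz--Koester inclusion shows that hardly more than $K$ cosets are left,
and a random sampling argument shows that almost all products of two cosets
overlap no more than they would for independent commuting generators.

The initial subgroup could be taken from the quantitative structure theorems
just mentioned. As we need far less than they provide, we construct it in the
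appendix, following an idea outlined in~\cite{b:jt}.

\section{Notation and Tools}\label{s:tools}

From now on, $A$ is a finite set of size $k\ge1$ with $|A^2|\le Kk$. We let
$G:=\gen A$, and all sets and subgroups considered lie in $G$. Logarithms
with no base indicated are natural.

The \emph{left classes} of a subgroup $H$ are the non-empty sets $A\cap xH$,
and its \emph{right classes} are the non-empty sets $A\cap Hx$. We denote
their numbers by $\lam(H)$ and $\rho(H)$, respectively. Replacing $A$ with
$A^{-1}$ interchanges left and right, so that every statement below has a
mirror image. If $a,b,a',b'\in A$ satisfy $ab=a'b'$, then
$a'^{-1}a=b'b^{-1}$, and so for every subgroup $H$,
\begin{equation}\label{e:rel}
  aH=a'H\quad\text{if and only if}\quad Hb=Hb'.
\end{equation}

To \emph{adjoin} some elements to $H$ is to pass to the subgroup generated by
$H$ and these elements. A class of $H$ is then \emph{merged} if it is
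properly contained in a class, on the same side, of the new subgroup. If $u$
left classes are merged, then $\lam$ decreases by at least $u/2$.

For finite non-empty sets $X$ and $Y$ we have the Cauchy--Schwarz estimate
\begin{equation}\label{e:cs}
  \sum_{y,y'\in Y}|Xy\cap Xy'| = \sum_{x,x'\in X}|xY\cap x'Y|
                                        \ge \frac{|X|^2|Y|^2}{|XY|},
\end{equation}
and the inclusions of Katz and Koester~\cite{b:kk}:
\begin{equation}\label{e:kk}
  X(Y\cap Yg)\seq XY\cap XYg,\qquad (X\cap gX)Y\seq XY\cap gXY.
\end{equation}
We also use the following classical inequality.

\begin{theorem}[Kemperman~\cite{b:k}]\label{t:k}
Finite non-empty subsets $X$ and $Y$ of a torsion-free group satisfy
$|XY|\ge|X|+|Y|-1$.
\end{theorem}

The next lemma is standard.

\begin{lemma}\label{l:cover}
If a subgroup $H$ has a right class of size $m$, then $\lam(H)\le Kk/m$.
Consequently, $\lam(H)\le K\rho(H)$ and $\rho(H)\le K\lam(H)$.
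\end{lemma}

\begin{proof}
Let $B$ be the class in question. By~\eqref{e:rel}, the subsets $aB$ of $A^2$
are pairwise disjoint as $a$ runs over representatives of the left classes.
For the second assertion, take the largest class on either side.
\end{proof}

For a finite non-empty set $S$ with the uniform measure, let $\ent_S(H)$ be
the Shannon entropy of the partition of $S$ by the left cosets of $H$. It is
non-negative, does not exceed the logarithm of the number of parts, and does
not increase as $H$ grows.

\begin{lemma}\label{l:ent}
If $g\notin H$, then
  $$ \ent_S(H)-\ent_S(\gen{H,g}) \ge \frac{|S\cap Sg|}{2|S|}. $$
\end{lemma}

\begin{proof}
Let $C$ be a part of the partition determined by $\gen{H,g}$, and let $C_0$
be the largest of the parts into which it is split by the cosets of $H$. If
$x\in C\cap Sg$, then $x$ and $xg^{-1}$ both lie in $C$, but not both lie in
$C_0$. Hence $|C\cap Sg|\le2|C\stm C_0|$, and the entropy of the finer
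partition conditioned on $C$ is at least
  $$ \log\frac{|C|}{|C_0|} \ge \frac{|C\stm C_0|}{|C|}
                                        \ge \frac{|C\cap Sg|}{2|C|}. $$
It remains to multiply by $|C|/|S|$ and sum over $C$.
\end{proof}

Our last tool supplies the initial subgroup. Its proof is given in the
appendix.

\begin{lemma}\label{l:start}
Let $\delta>0$, and let $K$ be sufficiently large in terms of $\delta$. There
is a subgroup $H$, generated by a finite subgroup $F$ and at most $K^\delta$
further elements, such that
  $$ \lam(H)\le\exp(K^\delta)\quad\text{and}\quad |F|\le\exp(K^\delta)\,k. $$
\end{lemma}

\section{Proofs of Theorems~\ref{t:all} and~\ref{t:tf}}\label{s:proofs}

The group $G$ is generated by any subgroup $H$ together with representatives
of its left classes, or of its right classes. Our aim is therefore to make
$\lam(H)$ and $\rho(H)$ small while adjoining only $o(K)$ elements. The first
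lemma brings these numbers close to $K$.

\begin{lemma}\label{l:few}
Let $H_0$ be a subgroup, and let $M$ be an integer with
$\sqrt{2K}\le M\le K$. By adjoining at most $24M\log(2K\lam(H_0))$ elements
to $H_0$, one can obtain a subgroup $H$ with $\lam(H)\le64K^3/M^2$.
\end{lemma}

\begin{proof}
Write $\lam_0:=\lam(H_0)$, let $A^*$ be the union of those left classes of
$H_0$ which have at least $k/(2\lam_0)$ elements, and put $S:=AA^*$. Then
$|A^*|\ge k/2$. For $a\in A$ and $b\in A^*$ we have
$a(A\cap bH_0)\seq S\cap abH_0$, so that $S$ meets at most $2K\lam_0$ left
cosets of $H_0$. Thus the non-negative quantity
  $$ \ent_A(H)+\ent_S(H)+\log\lam(H) $$
is at most $3\log(2K\lam_0)$ for $H=H_0$. Starting from $H_0$, and keeping
$A^*$ and $S$ fixed, we adjoin elements one at a time for as long as a single
element decreases this quantity by at least $1/(8M)$. The process ends after
at most $24M\log(2K\lam_0)$ steps. Let $H$ be the resulting subgroup, and let
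$\lam:=\lam(H)$; all classes below are those of $H$.

Each of the three summands is monotonic. Hence, for every $g\notin H$,
Lemma~\ref{l:ent} gives
\begin{equation}\label{e:unpop}
  |A\cap Ag|<\frac kM\quad\text{and}\quad |S\cap Sg|<\frac{Kk}M.
\end{equation}
Also, $\lam(\gen{H,g})>(1-1/(8M))\lam$, and so
\begin{equation}\label{e:merge}
  \text{adjoining $g$ to $H$ merges fewer than $\lam/(4M)$ left classes.}
\end{equation}

We claim that if $g\notin H$, then $A^*\cap A^*g$ meets fewer than $2K/M$
right classes. Otherwise, this set contains elements $b_1,\dotsc,b_n$ from
distinct right classes, where $n:=\lceil2K/M\rceil\le M$. By~\eqref{e:kk} and
the first inequality in~\eqref{e:unpop},
  $$ |S\cap Sg| \ge |Ab_1\cup\dotsb\cup Ab_n|
       \ge nk-\binom n2\frac kM \ge \frac{nk}2 \ge \frac{Kk}M, $$
contradicting the second inequality.

Let $U$ be the union of the $M$ largest right classes, or of all of them if
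there are fewer than $M$. We show that
\begin{equation}\label{e:U}
  |U| \ge \frac{M^2k}{48K^2}.
\end{equation}
This is clear if $|U|\ge k/4$. If not, then $W:=A^*\stm U$ has at least $k/4$
elements, and every right class meeting $W$ has at most $|U|/M$ elements.
Consequently, at most $|W||U|/M$ pairs $(x,x')\in W\times W$ satisfy
$Hx=Hx'$. For any other pair, the claim with $g=x'x^{-1}$ gives
$|Wx\cap Wx'|\le2K|U|/M^2$. By~\eqref{e:cs},
  $$ \frac{|W|^4}{Kk} \le \sum_{x,x'\in W}|Wx\cap Wx'|
       \le |W|^2|U|\Big(\frac1M+\frac{2K}{M^2}\Big)
       \le \frac{3K}{M^2}\,|W|^2|U|, $$
and~\eqref{e:U} follows.

Finally, let $T$ be a set of representatives of the left classes, and let
$B\seq U$ be a right class. The $\lam$ sets $tB$ with $t\in T$ are pairwise
disjoint. Given another right class $B'\seq U$, fix $g\in B'B^{-1}$. If $tB$
meets $t'B'$, where $t,t'\in T$, then $t\ne t'$, and by~\eqref{e:rel} the
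elements $t$ and $t'$ lie in the same left coset of $\gen{H,g}$. In view
of~\eqref{e:merge}, fewer than $\lam/(4M)$ of the sets $tB$ meet $TB'$.
Therefore at least $3\lam/4$ of them are disjoint from $T(U\stm B)$. Summing
over $B$, we get $Kk\ge|TU|\ge\frac34\lam|U|$, and the assertion follows
from~\eqref{e:U}.
\end{proof}

The second lemma is the source of the constant $2$. We fix
  $$ \eps:=1/60,\qquad E:=K^{1-\eps},\qquad N:=64K^{1+2\eps}. $$

\begin{lemma}\label{l:two}
Let $H_0$ be a subgroup with $\lam(H_0),\rho(H_0)\le N$. By adjoining $O(E)$
elements to $H_0$, one can obtain a subgroup $H$, with left classes
$(A_i)_{i\in I}$ and right classes $(B_j)_{j\in J}$, for which there are sets
$\cP,\cQ\seq I\times J$ such that
\begin{itemize}
\item[(i)] no group element lies in $A_iB_j$ for three distinct pairs
  $(i,j)\in\cP\cup\cQ$;
\item[(ii)] $\sum_{(i,j)\notin\cP}|B_j|=O(Ek)$ and
  $\sum_{(i,j)\notin\cQ}|A_i|=O(Ek)$.
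\end{itemize}
\end{lemma}

\begin{proof}
Let $r:=K^{1-4\eps}$. Starting from $H_0$, we perform the following two
operations for as long as either is available:
\begin{itemize}
\item[(a)] if a left or right class of size at least $k/E$ is not contained
  in the current subgroup, adjoin one of its elements;
\item[(b)] if $\lam+\rho$ can be decreased by at least $E$ by adjoining at
  most $r$ elements, adjoin them.
\end{itemize}
Operation (a) brings at least $k/E$ new elements of $A$ into the subgroup,
and so is performed at most $E$ times. Operation (b) is performed at most
$2N/E$ times. In all, at most $E+2Nr/E=129E$ elements are adjoined. Let $H$
be the resulting subgroup, and let $J^*$ be the set of those $j\in J$ with
$B_j\not\seq H$. Then $|J\stm J^*|\le1$, and
\begin{equation}\label{e:light}
  |B_j|<k/E,\quad j\in J^*.
\end{equation}

We say that two distinct pairs $(i,j)$ and $(i',j')$ \emph{collide} if
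$A_iB_j$ meets $A_{i'}B_{j'}$. By~\eqref{e:rel}, in this case $i\ne i'$ and
$j\ne j'$. For $i\in I$, let $\cF_i$ be the family of all sets
$\{j,j'\}\cap J^*$ such that $(i,j)$ collides with $(i',j')$ for some $i'$.
Each member of $\cF_i$ has one or two elements. Suppose that $R\seq J^*$
contains such a member, and that we adjoin to $H$ one element of each class
indexed by $R$. The new subgroup contains both $B_j$ and $B_{j'}$, and so
$A_i$ is merged with $A_{i'}$ by~\eqref{e:rel}.

Put $q:=r/(2N)$ and $h:=\lceil2/q^2\rceil=O(K^{12\eps})$. Call $i\in I$
\emph{exceptional} if $\cF_i$ has $h$ pairwise disjoint members. Choose
$R\seq J^*$ at random, including the elements independently with probability
$q$. For an exceptional $i$, the probability that $R$ contains no member of
$\cF_i$ is at most $(1-q^2)^h\le e^{-2}$. By Markov's inequality, this
happens for more than half of the exceptional indices with probability at
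most $2e^{-2}<1/2$, while $|R|>r$ has probability at most $1/2$. Thus, by
adjoining at most $r$ elements, we can merge at least half of the exceptional
classes. Since operation (b) is unavailable, there are fewer than $4E$
exceptional indices.

If $i$ is not exceptional, we let $J(i)$ be the union of a maximal collection
of pairwise disjoint members of $\cF_i$; this union meets every member of
$\cF_i$. For exceptional $i$ we let $J(i):=\varnothing$. Thus $J(i)\seq J^*$,
$|J(i)|\le2h$, and for non-exceptional $i$,
\begin{equation}\label{e:hub}
  \text{if $j\notin J(i)$ and $(i,j)$ collides with $(i',j')$, then
                                                          $j'\in J(i)$.}
\end{equation}
Interchanging left and right, we define the exceptional indices $j\in J$ and
the sets $I(j)\seq I$, which have the mirror properties.

Consider the graph on $J^*$ in which two distinct vertices are adjacent if
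they belong to a common set $J(i)$. The sum of its degrees is at most
$4h^2N$. Call a vertex \emph{heavy} if its degree exceeds $\sqrt K$. For
$i\in I$, let $J^+(i)\seq J^*$ consist of
\begin{itemize}
\item[--] the elements of $J(i)$, and all heavy vertices;
\item[--] the neighbours of the non-heavy elements of $J(i)$;
\item[--] the elements of the sets $J(i')$, where $i'\in I(j')$ for some
  $j'\in J(i)$.
\end{itemize}
Then
  $$ |J^+(i)| \le 2h+\frac{4h^2N}{\sqrt K}+2h\sqrt K+8h^3
                                           = O(K^{1/2+26\eps}). $$
Let $\cP$ be the set of all pairs $(i,j)$ with $i$ non-exceptional and
$j\notin J^+(i)$, and let $\cQ$ be given by the mirror construction.
By~\eqref{e:light},
  $$ \sum_{(i,j)\notin\cP}|B_j|
       \le 4Ek+N\cdot O(K^{1/2+26\eps})\cdot\frac kE
       = 4Ek+O(K^{1/2+29\eps}k) = O(Ek). $$
The same applies to $\cQ$, which proves (ii).

To prove (i), suppose that three pairs $(i_1,j_1)$, $(i_2,j_2)$, $(i_3,j_3)$
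from $\cP\cup\cQ$ collide with each other. By symmetry, we can assume that
the first two are in $\cP$. If the third pair is in $\cP$ too,
then~\eqref{e:hub} gives $j_2\in J(i_1)$ and $j_1,j_2\in J(i_3)$. Moreover,
$j_2$ is not heavy, since $j_2\notin J^+(i_2)$. Thus $j_1$ is a neighbour of
a non-heavy element of $J(i_1)$. If the third pair is in $\cQ$,
then~\eqref{e:hub} and its mirror image give
  $$ j_3\in J(i_1),\qquad i_2\in I(j_3),\qquad j_1\in J(i_2). $$
In both cases $j_1\in J^+(i_1)$, contrary to $(i_1,j_1)\in\cP$.
\end{proof}

We now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{t:all}]
Increasing $K$ if necessary, we can assume that it exceeds any given absolute
constant. Take the subgroup provided by Lemma~\ref{l:start} with
$\delta=1/200$, and apply Lemma~\ref{l:few} with $M:=\lceil E\rceil$. At the
cost of $O(K^{1-\eps+\delta})=O(K^{0.99})$ generators, we get a subgroup with
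$\lam\le N$, and then $\rho\le KN$ by Lemma~\ref{l:cover}. The mirror image
of Lemma~\ref{l:few} gives, at the cost of $O(E\log K)$ more generators, a
subgroup with $\lam,\rho\le N$. To this subgroup we apply Lemma~\ref{l:two}.

The resulting subgroup $H$ is generated by the finite group $F$ of
Lemma~\ref{l:start} and $s=O(K^{0.99})$ further elements. Write
$\lam:=\lam(H)$. By Lemma~\ref{l:two},
  $$ 2Kk \ge 2|A^2| \ge \sum_{(i,j)\in\cP}|A_iB_j|
                       \ge \sum_{(i,j)\in\cP}|B_j| = \lam k-O(Ek), $$
whence $\lam\le2K+O(E)$. Since $G$ is generated by $F$ and $s+\lam$ elements,
the first assertion follows. So does the second, as
$d(F)\le\log_2|F|\le\log_2k+O(K^\delta)$.
\end{proof}

In a torsion-free group, Kemperman's inequality allows us to count the left
and the right classes at the same time.

\begin{proof}[Proof of Theorem~\ref{t:tf}]
There is nothing to prove if $|A^2|\ge dk$. Otherwise, we take for $K$ the
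larger of $d$ and a suitable absolute constant, and construct $H$ as in the
previous proof. Now $F$ is trivial. Writing $\lam:=\lam(H)$ and
$\rho:=\rho(H)$, we therefore have
  $$ d-s\le\lam,\rho\le k,\qquad s=O(d^{0.99}). $$
By Lemma~\ref{l:two} and Theorem~\ref{t:k},
\begin{align*}
  2|A^2| &\ge \sum_{(i,j)\in\cP\cup\cQ}\big(|B_j|+|A_i|-1\big) \\
         &\ge \sum_{(i,j)\in\cP}|B_j|+\sum_{(i,j)\in\cQ}\big(|A_i|-1\big) \\
         &\ge \lam k+\rho(k-\lam)-O(Ek) \\
         &=   k^2-(k-\lam)(k-\rho)-O(Ek).
\end{align*}
Both $k-\lam$ and $k-\rho$ lie between $0$ and $\min\{k,k-d+s\}$. As
$d\le k$, their product is at most $(k-d)^2+2sk$. Hence
  $$ |A^2| \ge dk-\frac{d^2}2-sk-O(Ek) = dk-\binom d2-O(d^{0.99}k), $$
as required.
\end{proof}

\appendix
\section{A large subgroup with few generators}

Here we prove Lemma~\ref{l:start}. Let $G$ act on the real space $\ell^2(G)$
by left translations, $(gf)(x):=f(g^{-1}x)$. An unmarked norm is the
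$\ell^2$-norm of a vector, or the Hilbert--Schmidt norm of an operator.

We need versions of two known lemmas, and include their short proofs.

\begin{lemma}[after Sanders~\cite{b:s}]\label{l:s}
Let $t\ge1$ be an integer, $\theta:=K^{-1/t}$, and $\beta:=(2K)^{-2^t}$.
There are a non-empty set $S\seq A^2$, an element $a\in A$, and a set
$Q\seq A$ with $|Q|\ge\beta k$, such that $|aS\cap xS|\ge\theta|S|$ for all
$x\in Q$.
\end{lemma}

\begin{proof}
Let $\alpha_i:=2K(2K)^{-2^i}$, so that $\alpha_0=1$ and
$\alpha_{i+1}=\alpha_i^2/(2K)$. Let $f_i$ be the minimum of $|BA|$ over the
sets $B\seq A$ with $|B|\ge\alpha_ik$. Since $k\le f_i\le Kk$, there is
$0\le i<t$ with $f_{i+1}\ge\theta f_i$. Choose $B$ attaining $f_i$, and let
$S:=BA$. By~\eqref{e:cs}, some $a\in A$ satisfies
$\sum_{x\in A}|aB\cap xB|\ge|B|^2/K$. It follows that at least
$|B|/(2K)\ge\beta k$ elements $x\in A$ have
  $$ |B\cap a^{-1}xB| \ge \frac{|B|^2}{2Kk} \ge \alpha_{i+1}k. $$
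For these elements, \eqref{e:kk} gives
$|aS\cap xS|\ge f_{i+1}\ge\theta|S|$.
\end{proof}

\begin{lemma}[after Croot and Sisask~\cite{b:cs}]\label{l:cs}
Let $X,Y\seq G$ be finite and non-empty, let $\nu$ be a probability measure
on $X$ with largest atom $\nu_0$, and let $w:=\sum_{x\in X}\nu(x)\,x\xi$,
where $\xi\in\ell^2(G)$ is a unit vector. For every integer $n\ge1$ there is
$Y'\seq Y$ with $|Y'|\ge\frac12(\nu_0|YX|)^{-n}|Y|$ such that
$\|yw-y'w\|\le3/\sqrt n$ for all $y,y'\in Y'$.
\end{lemma}

\begin{proof}
If $x_1,\dotsc,x_n$ are sampled independently from $\nu$, then the
expectation of $\|n^{-1}\sum_ix_i\xi-w\|^2$ is at most $1/n$. Hence at least
$\frac12\nu_0^{-n}$ tuples $(x_1,\dotsc,x_n)$ give an average within
$\sqrt{2/n}$ of $w$. Translate these tuples on the left by all $y\in Y$. Some
$n$-tuple of elements of $YX$ arises in this way from at least
$\frac12\nu_0^{-n}|Y|/|YX|^n$ elements $y$, and all the corresponding vectors
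$yw$ are within $\sqrt{2/n}$ of one and the same vector.
\end{proof}

The second and third steps below adapt the weighted Peter--Weyl argument
sketched by Jing and Tran~\cite{b:jt}. We take from them the vector which is
a weighted average of nearby translates, the operator associated with it, and
the resulting length function and almost additive matrices. The fourth step
is a variant of Gromov's short basis argument~\cite{b:g}.

\begin{proof}[Proof of Lemma~\ref{l:start}]
Throughout, $K$ is large and $o(1)$ refers to $K\to\infty$.

\smallskip
\emph{Step 1: a vector with many almost-periods.}
Apply Lemma~\ref{l:s} with $t:=\lceil\sqrt{\log K}\,\rceil$, and put
  $$ n:=\lceil900\,\theta^{-2}\rceil,\qquad L:=2(K/\beta)^n. $$
Then $\log L=K^{o(1)}$ and $L\ge K/(\theta^2\beta)$. Let
$\xi:=|S|^{-1/2}1_S$ and $w:=|Q|^{-1}\sum_{x\in Q}x\xi$. We have
$\|w\|\ge\gen{w,a\xi}\ge\theta$, and we set $\phi:=w/\|w\|$. This is a
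non-negative unit vector with
\begin{equation}\label{e:l1}
  \sum_{g\in G}\gen{g\phi,\phi} = \|\phi\|_1^2 \le |S|/\theta^2 \le Lk.
\end{equation}
Lemma~\ref{l:cs} with $X=Q$ and $Y=A$ yields at least $k/L$ elements $g$ with
$\|g\phi-\phi\|\le0.1$. Thus,
\begin{equation}\label{e:ap}
  \gen{g\phi,\phi}\ge0.99\quad\text{for at least $k/L$ elements $g$.}
\end{equation}
Suppose that $H$ is a subgroup whose largest right class has size $m$. For
each right coset $C$ of $H$, there are at most $m|S|$ pairs
$(x,y)\in Q\times S$ with $xy\in C$, so that the sum of $\phi$ over $C$ is at
most $m|S|^{1/2}/(\theta\beta k)$. Multiplying by $\|\phi\|_1$, we get
\begin{equation}\label{e:back}
  \sum_{g\in H}\gen{g\phi,\phi} \le \frac{m|S|}{\theta^2\beta k} \le Lm.
\end{equation}

\smallskip
\emph{Step 2: an extremal vector.}
Let $p$ be the smallest even integer with $p\ge30\log L$; then $p\to\infty$
and $p=K^{o(1)}$. For $u\in\ell^2(G)$, put
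  $$ c_x(u):=\gen{u,x\phi},\qquad \Phi(u):=\sum_{x\in G}c_x(u)^p. $$
By Young's inequality and~\eqref{e:l1}, we have
$\sum_xc_x(u)^2\le Lk\|u\|^2$. Hence the supremum $\Lambda$ of $\Phi$ on the
unit sphere is finite, and $\Lambda\ge0.99^pk/L$ by~\eqref{e:ap}.

This supremum is attained. Indeed, let $(u_i)$ be a maximizing sequence.
Since $\Phi(u_i)\le Lk\max_x|c_x(u_i)|^{p-2}$ and $\Phi$ is translation
invariant, we can assume that $|\gen{u_i,\phi}|$ is bounded away from zero,
and then that $u_i$ converges weakly to some $v\ne0$. The Brezis--Lieb
lemma~\cite{b:bl} says that $\|f_i\|_p^p=\|f\|_p^p+\|f_i-f\|_p^p+o(1)$, as
$i\to\infty$, for any bounded sequence in $\ell^p$ converging pointwise to
$f$. Applying it to $f_i(x):=c_x(u_i)$, we obtain
  $$ \Lambda \le \Lambda\big(\|v\|^p+(1-\|v\|^2)^{p/2}\big). $$
As $p>2$, this forces $\|v\|=1$. The convergence is thus strong, and
$\Phi(v)=\Lambda$. Replacing $v$ with $|v|$, we assume that the numbers
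$c_x:=c_x(v)$ are non-negative.

Let $X:=\{x\in G\colon c_x\ge0.8\}$. Then $|X|\le2Lk$ and
\begin{equation}\label{e:tail}
  \Lambda^{-1}\sum_{x\notin X}c_x^{p-2}
            \le 0.8^{p-4}\,0.99^{-p}L^2 \le e^{-p/10}.
\end{equation}
In particular, $X$ is non-empty.

\smallskip
\emph{Step 3: a length function.}
For $u\in\ell^2(G)$, define a positive semidefinite operator $D_u$ by
  $$ D_uf := \Lambda^{-1}\sum_{x\in G}c_x(u)^{p-2}c_x(f)\,x\phi. $$
We have $D_{gu}=gD_ug^{-1}$, the derivative of the map $u\mapsto D_uu$ is
$(p-1)D_u$, and the Lagrange condition at the maximum of $\Phi$ reads
$D_vv=v$. By H\"older's inequality,
  $$ \sum_{x\in G}|c_x(u_1)\dotsm c_x(u_p)|
                             \le \Lambda\|u_1\|\dotsm\|u_p\|. $$
Therefore, for $u$ and $u'$ in the unit ball,
\begin{equation}\label{e:lip}
  \|D_u-D_{u'}\|_{\rm op} \le p\|u-u'\|.
\end{equation}

By~\eqref{e:tail}, the trace of $D_v$ is at most $0.8^{-2}+e^{-p/10}<2$, and
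so at most $8p$ of its eigenvalues are at least $1/(4p)$. Hence
$[1/(4p),1/(2p)]$ contains an open interval of length $1/(36p^2)$ which is
free of eigenvalues. Let $P$ be the orthogonal projection onto the span of
the eigenvectors whose eigenvalues lie to the right of this interval. The
rank of $P$ is at most $8p$, and $Pv=v$.

Let $g\in G$ and $u:=gv-v$. If $e$ is a unit eigenvector of $D_v$ in the
range of $P$, with eigenvalue $\mu$, then $D_{gv}\,ge=\mu\,ge$. Thus
$\|(D_v-\mu)ge\|\le p\|u\|$ by~\eqref{e:lip}, and the gap in the spectrum
gives $\|(1-P)ge\|\le36p^3\|u\|$. Consequently,
\begin{equation}\label{e:inv}
  \|(1-P)gP\| = O\big(p^{7/2}\|gv-v\|\big).
\end{equation}
Furthermore,
  $$ u = D_{gv}\,gv-D_vv = (p-1)\int_0^1D_{v+\tau u}\,u\,d\tau, $$
whence $\|u-(p-1)D_vu\|\le\frac12p^2\|u\|^2$ by~\eqref{e:lip}. On the kernel
of $P$ the operator norm of $(p-1)D_v$ is at most $1/2$, and it follows that
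$\|(1-P)u\|\le p^2\|u\|^2$. In particular,
\begin{equation}\label{e:detect}
  \|u\|\le2\|Pu\|\quad\text{if}\ \|u\|\le1/(2p^2).
\end{equation}

Now define
  $$ \ell(g):=\|(g-1)P\|,\qquad Z(g):=P(g-1)P. $$
Clearly, $\ell(g^{-1})=\ell(g)$, $\ell(gg')\le\ell(g)+\ell(g')$,
$\|gv-v\|\le\ell(g)$, and $\|Z(g)\|\le\ell(g)$. Since
$Z(gg')-Z(g)-Z(g')=P(g-1)(g'-1)P$, we have
\begin{equation}\label{e:add}
  \|Z(gg')-Z(g)-Z(g')\| \le \ell(g)\ell(g').
\end{equation}
Also, $Pu=Z(g)v$ and $\ell(g)\le\|Z(g)\|+\|(1-P)gP\|$. Together
with~\eqref{e:inv} and~\eqref{e:detect}, this shows that
\begin{equation}\label{e:comp}
  \ell(g)\le p^4\|Z(g)\|\quad\text{if}\ \ell(g)\le1/(2p^2).
\end{equation}

\smallskip
\emph{Step 4: the short elements need few generators.}
Call $g$ \emph{short} if $\ell(g)\le p^{-11}$, and let $H_1$ be the subgroup
generated by the short elements. A short element maps $X$ into the finite set
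$\{x\colon c_x\ge0.7\}$, so there are only finitely many of them. The
subgroup $F_1:=\{g\colon\ell(g)=0\}$ fixes $v$ and hence preserves $X$, so
that $|F_1|\le2Lk$.

For as long as possible, choose $g_i$ to be a short element of the smallest
length outside $\gen{F_1,g_1,\dotsc,g_{i-1}}$. The elements chosen generate
$H_1$ together with $F_1$, and $0<\ell(g_1)\le\ell(g_2)\le\dotsb$. We claim
that there are fewer than $p^3$ of them.

Suppose not. For $i\le p^3$, let $s_i$ be the integer power of $2$ with
$\ell(g_i)\le s_i<2\ell(g_i)$, and let $z_i:=Z(g_i)/s_i$. The $2^{p^3}$
subset sums of the $z_i$ lie in a ball of radius $p^3$ in a Euclidean space
of dimension at most $64p^2$. Since $2^{p^3}>(1+2p^8)^{64p^2}$, the sums over
some two distinct subsets are within $p^{-5}$ of each other. Thus there are
$j\le p^3$ and $\eta_1,\dotsc,\eta_{j-1}\in\{0,\pm1\}$ with
  $$ \Big\|z_j+\sum_{i<j}\eta_iz_i\Big\| \le p^{-5}. $$
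The numbers $n_i:=\eta_is_j/s_i$ are integers, and we let
$g:=g_jg_1^{n_1}\dotsm g_{j-1}^{n_{j-1}}$. This is a product of elements
$g_i^{\pm1}$ of total length at most $p^3s_j$. Applying~\eqref{e:add}
repeatedly, and using its special case $\|Z(g_i^{-1})+Z(g_i)\|\le\ell(g_i)^2$,
we get
  $$ \|Z(g)\| \le p^{-5}s_j+2(p^3s_j)^2 \le 5p^{-5}s_j. $$
Since $\ell(g)\le p^3s_j\le2p^{-8}$, estimate~\eqref{e:comp} applies and
gives $\ell(g)\le5s_j/p<\ell(g_j)$. However,
$g\notin\gen{F_1,g_1,\dotsc,g_{j-1}}$, which contradicts the choice of $g_j$.

\smallskip
\emph{Step 5: there are many short elements.}
For $x,x'\in X$ we have $\gen{x\phi,x'\phi}\ge2\cdot0.8^2-1>1/4$. Hence
$|X^{-1}X|\le4Lk$ by~\eqref{e:l1}. Put
  $$ \sigma:=\Lambda^{-1}\sum_{x\in X}c_x^{p-1},\qquad
                    \nu(x):=\frac{c_x^{p-1}}{\sigma\Lambda}\quad(x\in X). $$
By~\eqref{e:tail} and the equality $D_vv=v$, we have $1/2\le\sigma\le5/4$ and
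  $$ \Big\|v-\sigma\sum_{x\in X}\nu(x)\,x\phi\Big\| \le e^{-p/10}. $$
The atoms of $\nu$ are at most $2/\Lambda\le e^p/k$, and in particular
$|X|\ge e^{-p}k$. We apply Lemma~\ref{l:cs} with $\xi=\phi$, $Y=X^{-1}$, and
$p^{32}$ in place of $n$. This gives a set $X'\seq X$ with
$|X'|\ge\exp(-p^{34})k$ such that
  $$ \|x^{-1}v-x'^{-1}v\| \le 4p^{-16}+2e^{-p/10} \le p^{-15},
                                                   \quad x,x'\in X'. $$

Fix $x_0\in X'$, and for $x\in X'$ write $y_x:=x_0x^{-1}$. Then
$\|(1-P)y_xP\|=O(p^{-23/2})$ by~\eqref{e:inv}. The operators $Py_xP$ are
given by matrices of order at most $8p$ with entries in $[-1,1]$. By the
pigeonhole principle, there is $X''\seq X'$ with $|X''|\ge\exp(-p^{35})k$ on
which these operators are within $p^{-12}$ of each other. For $x,x'\in X''$
we obtain
  $$ \ell(xx'^{-1}) = \|(y_{x'}-y_x)P\|
                          \le p^{-12}+O(p^{-23/2}) \le p^{-11}, $$
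so that $xx'^{-1}\in H_1$.

Finally, fix $x_1\in X''$, and let $H:=x_1^{-1}H_1x_1$ and
$F:=x_1^{-1}F_1x_1$. The subgroup $H$ contains $x_1^{-1}X''$, and each
element $g$ of this set has $\gen{g\phi,\phi}>1/4$. By~\eqref{e:back}, some
right class of $H$ has at least $|X''|/(4L)$ elements, and
Lemma~\ref{l:cover} yields
  $$ \lam(H) \le 4KL\exp(p^{35}) \le \exp(p^{36}). $$
Moreover, $H$ is generated by $F$ and fewer than $p^3$ elements, and
$|F|\le2Lk\le e^pk$. Since $p=K^{o(1)}$, the lemma follows.
\end{proof}

\end{document}
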